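# The equivariant ordinary cohomology of Grassmannians and flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be cyclic of prime order. The $RO(G)$-graded cohomology of the Grassmannian of a $G$-representation is known to be free. The degrees of its generators have been unknown, because Schubert cells support differentials. On every partial flag manifold of every complex representation of $G$, we construct a decomposition into representation cells with no differentials. This gives a closed formula for the cohomology with Burnside ring coefficients. We also solve the real problem for $C_2$, and we compute the cohomology of all $C_2$-Grassmannians in the gradings extended by the tautological bundle. For multiples of the regular representation, the generators are counted by a Macdonald polynomial.

## 1. Introduction

Let $G=C_p$ with $p$ prime. Write $H_G^\star$ for $RO(G)$-graded ordinary cohomology with coefficients in the Burnside Mackey functor $\underline A$. Representations and their dimensions are complex, and $\lambda$ is a nontrivial character.

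We treat in parallel the **real case**. There $p=2$, representations and dimensions are real, $\lambda=\sigma$ is the sign representation, and the coefficients are $\underline{\mathbb F}_2$.

### Previous results

Lewis [Le] computed $H^\star_G$ of complex projective spaces; see also [BDK]. Ferland and Lewis [FL] proved that complex Grassmannians have free homology. Kronholm [Kr] and Hogle and May [HM] proved freeness in the real case. These theorems do not give the degrees of the generators, which are shifted away from those of the Schubert cells by unknown differentials.

Dugger [Du] solved the problem for infinite real Grassmannians. Hogle solved it for $\mathrm{Gr}_k(\mathbb R^{a+\sigma})$, $\mathrm{Gr}_2(\mathbb R^{a+2\sigma})$ and their complex analogues [Ho1]. He settled further small cases by computer in [Ho2], where the general case is recorded as unknown.

Costenoble, Hudson and Tilson [CHT] computed the cohomology of $\mathbb P(\mathbb C^{a+b\sigma})$ in the extended grading of [CW], and proposed Grassmannians and Schubert calculus as the next goal. Costenoble and Hudson have since treated $BU(2)$, $BT^2$ and quadrics, including Grassmannians of planes in $\mathbb C^4$ [CH1, CH2].

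### New results

Write $V=L_1\oplus\dots\oplus L_n$ with $L_i=\lambda^{c_i}$ and $c_i\in\mathbb F_p$. Call $c_i$ the *colour* of $i$, and put
$$h_i=\#\{j\le i:c_j=c_i\}.$$
The ordering is **layered** if $h_1\le\dots\le h_n$. Every $V$ has a layered ordering: list the characters that occur, then those that occur at least twice, and so on. We always use such an ordering.

For $\mathbf k=(k_1,\dots,k_r)$ with $k_j\ge0$ and $\sum k_j=n$, let $\mathrm{Fl}_{\mathbf k}(V)$ be the manifold of orthogonal decompositions $V=E_1\oplus\dots\oplus E_r$ with $\dim E_j=k_j$. A *word* is a sequence $w=(w_1,\dots,w_n)$ in which each letter $j$ occurs $k_j$ times.

Let $i^+$ be the next index after $i$ with the same colour. If there is none, set $w_{i^+}=r$. Let $(b,a]=\{b+1,\dots,a\}$ denote a cyclic interval modulo $r$, empty if $a=b$. Define
$$W_w=\bigoplus_{j<i,\ \ w_j\in(w_i,\,w_{i^+}]}\lambda^{c_i-c_j},\qquad \mathrm{Des}(w)=\{i:w_i>w_{i^+}\}.$$

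**Theorem A.** *For all $p$, $V$ and $\mathbf k$, the manifold $\mathrm{Fl}_{\mathbf k}(V)$ has a filtration with quotients $S^{W_w}$, one for each word, all of whose connecting maps in cohomology vanish. Moreover,*
$$H\underline A\wedge \mathrm{Fl}_{\mathbf k}(V)_+\simeq\bigvee_w H\underline A\wedge S^{W_w}$$
*as $H\underline A$-modules. Thus $H_G^\star(\mathrm{Fl}_{\mathbf k}(V))$ is free on generators in the degrees $W_w$. The dimensions $d(w)=\dim W_w$ and $m(w)=\dim W_w^G$ are*
$$d(w)=\sum_{i\in \mathrm{Des}(w)}i+\#\bigl\{j<i: w_j>w_i,\ c_i\notin\{c_j,\dots,c_{i-1}\}\bigr\},\qquad m(w)=\sum_{i\in \mathrm{Des}(w)}h_i. \tag{1}$$
*The same holds in the real case.*

For example, Hogle's algorithm leaves two possibilities for $\mathrm{Gr}_3(\mathbb R^{5+2\sigma})$. Writing $x^dy^{d-m}$ for a generator, the answer is
$$\begin{aligned}1&+(x+x^2)y+(x^2+3x^3+4x^4+2x^5+x^6)y^2+(2x^5+4x^6+3x^7+x^8)y^3\\&+(x^7+3x^8+3x^9+2x^{10})y^4+(x^{11}+x^{12})y^5 .\end{aligned}$$

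Next let $p=2$, $n=a+b$, and let $\omega$ be the tautological bundle of $\mathrm{Gr}_k(\mathbb C^{a+b\sigma})$. Define Laurent polynomials $P^\ell_k(a,b)$ in $q,z$ as follows. They vanish unless $0\le k\le n$, and $P_0^\ell(0,0)=1$. For $n>0$,
$$P^\ell_k(a,b)=\begin{cases}P^\ell_{k-1}(a-1,b)+(qz)^kP^{\ell-1}_k(a-1,b)&\ell\ge0,\ a\ge b,\\ P^\ell_k(a,b-1)+q^{n-k}z^{\ell+b-1}P^{\ell-1}_{k-1}(a,b-1)&\ell\ge0,\ a<b,\\ z^{\ell b}P^{-\ell}_{n-k}(a,b)&\ell<0.\end{cases}\tag{2}$$

**Theorem B.** *For every $\ell\in\mathbb Z$, the module $H_{C_2}^{\ell\omega+RO(C_2)}(\mathrm{Gr}_k(\mathbb C^{a+b\sigma}))$ is free. It has one generator in degree $\ell(\omega-2k)+2m+2(d-m)\sigma$ for each monomial $q^dz^m$ of $P_k^\ell(a,b)$, counted with multiplicity. In the real case the same holds with degrees $\ell(\omega-k)+m+(d-m)\sigma$.*

The case $k=1$ is the additive theorem of [CHT].

Finally, let $n=ap$ and $\Delta=\det(x_i^\alpha y_i^\beta)$, with rows $1\le i\le n$ and columns $0\le\alpha<p$, $0\le\beta<a$. The *Garsia–Haiman ring* [GH] of this rectangle over a field $K$ is $K[x,y]/\mathrm{Ann}(\Delta)$. Here monomials act by contraction, that is, by lowering exponents.

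**Theorem C.** *Let $V$ be the sum of $a$ copies of the regular representation.*

1. *The generators are counted by a modified Macdonald polynomial:*
$$\sum_{\mathbf k}\sum_w q^{d(w)}z^{m(w)}X^{\mathbf k}=\widetilde H_{(p^a)}(X;q,q^pz).$$
2. *Every class in $H_G^\star(\mathrm{Fl}_{\mathbf k}(V))$ is a characteristic class of the tuple of tautological bundles.*
3. *For the complete flag manifold, the bigraded ring $\mathrm{gr}\,\mathcal A$ of §3 is the Garsia–Haiman ring over $\mathbb F_p$. In the real case this ring is $H_G^\star(\mathrm{Fl}(V))\otimes_{H_G^\star(\mathrm{pt})}\mathbb F_2$.*

We do not use Haiman's $n!$ theorem [Ha], which concerns characteristic zero. Our argument proves its rectangular case over every field.

Products can be computed from the embedding in Proposition 2. We do not give a presentation of the ring for general $V$. Nor do we treat the remaining gradings of [CW], which exist when the fixed set has more than two components.

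The proofs rest on two ideas. First, we reorder the summands $E_j$ at each step of the Schubert construction. Second, we deform the defining equation of the flag manifold until the obstruction to splitting can be tested in codimension three, where only linear and quadratic equations matter.

## 2. The cells

Write $V=V'\oplus L_n$. Let $\mathbf k-\varepsilon_j$ be $\mathbf k$ with $k_j$ lowered by one.

**Lemma 1.** *Let $j_1,\dots,j_r$ be any ordering of $1,\dots,r$, and put $X_a=\{L_n\subset E_{j_1}\oplus\dots\oplus E_{j_a}\}$. Then $X_a\setminus X_{a-1}$ is the total space of the $G$-vector bundle $\mathrm{Hom}(E_{j_1}\oplus\dots\oplus E_{j_{a-1}},L_n)$ over $\mathrm{Fl}_{\mathbf k-\varepsilon_{j_a}}(V')$.*

*Proof.* Project the flag $U_b=E_{j_1}\oplus\dots\oplus E_{j_b}$ to a flag $U'_b$ in $V'$. For $b\ge a$ we have $U_b=U_b'\oplus L_n$. For $b<a$, the $U_b$ are the graphs of the restrictions of a single linear map $U'_{a-1}\to L_n$, which is arbitrary. ∎

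Apply the lemma recursively, removing $L_n,L_{n-1},\dots,L_1$. Let $w_i$ record the index $j_a$ chosen when $L_i$ is removed. At that step use the cyclically decreasing ordering that starts at $w_{i^+}$. The indices preceding $w_i$ in this ordering form the interval $(w_i,w_{i^+}]$.

Each word $w$ thus gives an iterated vector bundle over the point $E_j=\bigoplus_{w_i=j}L_i$. An equivariant vector bundle over a representation is a product, so this stratum is $W_w$. In the lexicographic order of the choices, initial unions of strata are closed invariant semialgebraic sets. They are therefore subcomplexes of an equivariant triangulation. This is the filtration of Theorem A.

To prove (1), use the identity of indicator functions
$$[x\in(b,a]]=[x>b]-[x>a]+[b>a]$$
with $x=w_j$, $b=w_i$ and $a=w_{i^+}$, and sum over $j<i$. The last term contributes $\sum_{i\in\mathrm{Des}}(i-1)$. For fixed $j$ and a fixed colour of $i$, the first two terms telescope to $[w_j>w_i]$, where $i$ is the first index after $j$ of that colour. For the colour $c_j$ this is $[j\in\mathrm{Des}]$. This gives $d(w)$. Restricting to pairs with $c_i=c_j$ gives $m(w)$.

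## 3. Reduction to two filtrations

Call a finite based $G$-complex $Y$ *cellular* if it has a filtration by subcomplexes $Y_i$, starting at the base point, with $Y_i/Y_{i-1}\cong S^{W_i}$. Put
$$\mathcal A=\widetilde H^*(Y^G;\mathbb F_p),\qquad J^m=\widetilde H^{\ge 2m}(Y^G;\mathbb F_p).$$

Write $H^*(BG;\mathbb Z)=\mathbb Z[t]/(pt)$ with $t=c_1(\lambda)$. A Borel cohomology class $b$ gives an element $\bar b\in\mathcal A$: restrict to $Y^G$, reduce mod $p$, and set $t=1$. Let $F_d\subset \mathcal A$ be the image of $\widetilde H^{2d}_{\rm Bor}(Y;\mathbb Z)$. This increasing filtration is exhaustive by the localization theorem.

In the real case use $\mathbb F_2$-coefficients, $t=w_1(\sigma)$, and the degrees $d,m$ in place of $2d,2m$. In both cases set
$$\mathrm{gr}\,\mathcal A=\bigoplus_{d,m}\frac{F_d\cap J^m}{F_{d-1}\cap J^m+F_d\cap J^{m+1}}.$$

**Proposition 2.** *Let $Y$ be cellular. Let $\alpha=\sum n_c\lambda^c$ be a virtual representation with $\dim\alpha=d$ and $\dim\alpha^G=m$.*

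*In the complex case, $\widetilde H_G^{\alpha+1}(Y)\cong\mathcal A/(F_d+J^m)$. The multiplicative map*
$$\widetilde H^\alpha_G(Y)\to\widetilde H^{2d}_{\rm Bor}(Y;\mathbb Z)\times\widetilde H^{2m}(Y^G;\mathbb Z)$$
*is injective. Its image consists of the pairs $(b,y)$ with $\bar b\equiv(\prod_{c\ne0}c^{n_c})\,\bar y$ modulo $J^{m+1}$.*

*In the real case, if $\dim\mathcal A$ equals the number of cells, there is an exact sequence*
$$0\to\mathcal A/(F_{d-1}+J^{m-1})\to\widetilde H_G^\alpha(Y)\to F_d\cap J^m\to0 .$$

*Proof.* We use the Tate square [GM]. Let $\Phi$ be the geometric fixed point spectrum of $H\underline A$. The norm cofibre sequence shows that $\Phi$ is connective. It also shows that $\Phi\to H\mathbb Z^{tG}$ is the reduction $\mathbb Z\to\mathbb F_p$ on $\pi_0$ and an isomorphism on $\pi_i$ for $i>0$.

Since $Y$ and $Y^G$ have only even cells, the Borel, Tate and $\Phi$-cohomology groups below vanish in odd degrees. By localization, each even Tate group is $\mathcal A$. The Mayer–Vietoris sequence is therefore
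$$0\to\widetilde H^\alpha_G(Y)\to\widetilde H_{\rm Bor}^{2d}(Y)\oplus\widetilde\Phi^{2m}(Y^G)\to\mathcal A\to\widetilde H_G^{\alpha+1}(Y)\to0 .$$
The map on the second summand is induced by $\Phi\to H\mathbb Z^{tG}$, followed by multiplication by the Euler class $\prod_{c\neq0}(ct)^{n_c}$.

Compare the collapsing Atiyah–Hirzebruch spectral sequences of $Y^G$. The map $\widetilde\Phi^{2m}(Y^G)\to\widetilde H^{2m}(Y^G;\mathbb Z)$ is onto, its kernel maps isomorphically to $J^{m+1}$, and the whole group maps onto $J^m$. Both complex assertions follow.

In the real case, $\Phi^GH\underline{\mathbb F}_2\to H\mathbb F_2^{tG}$ is the connective cover. The same comparison identifies $\widetilde\Phi^m(Y^G)$ with $J^m$. The hypothesis gives equality in the Smith inequality, so Borel cohomology is free over $\mathbb F_2[t]$ and $\widetilde H^d_{\rm Bor}(Y)=F_d$. Now apply Mayer–Vietoris. ∎

**Proposition 3.** *Suppose $Y$ is cellular and, for all $d$ and $m$,*
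$$\dim(F_d\cap J^m)=\#\{i:\dim W_i\le d,\ \dim W_i^G\ge m\}.$$
*Then all connecting maps of the filtration vanish, and $H\underline A\wedge Y\simeq\bigvee_i H\underline A\wedge S^{W_i}$. The same holds in the real case with $H\underline{\mathbb F}_2$.*

*Proof.* Taking $d\gg0$ or $m\ll0$ gives the dimensions of $\mathcal A$, $F_d$ and $J^m$. By Proposition 2 and inclusion–exclusion,
$$\dim \widetilde H_G^{\alpha+1}(Y)=\sum_i\dim\widetilde H_G^{\alpha+1}(S^{W_i})$$
for every $\alpha$ as in that proposition. Let $\partial_i:\widetilde H_G^\alpha(Y_{i-1})\to\widetilde H_G^{\alpha+1}(S^{W_i})$ be the connecting map. Exactness gives
$$\dim\widetilde H_G^{\alpha+1}(Y_i)\le\dim\widetilde H_G^{\alpha+1}(Y_{i-1})+\dim\widetilde H_G^{\alpha+1}(S^{W_i})-\operatorname{rank}\partial_i .$$
Hence every $\partial_i$ vanishes in these degrees.

The class of $Y_i\to S^{W_i}$ in degree $W_i$ therefore extends to $Y$. These extensions define module maps $H\underline A\wedge Y_i\to\bigvee_{j\le i}H\underline A\wedge S^{W_j}$, which are equivalences by induction on $i$. So each $\widetilde H_G^\star(Y_i)$ has a basis that extends to $Y$, and the connecting maps vanish in all degrees. ∎

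## 4. A freeness theorem in commutative algebra

In this section $K$ is any field, and $c_1,\dots,c_n$ is a layered sequence from any finite set of colours. Put $\mu_c(i)=\#\{j\le i:c_j=c\}$, $\mu_c=\mu_c(n)$ and $h_0=0$. Layeredness gives
$$\mu_c(i)\le h_i\quad\text{for all }c,i. \tag{3}$$
The indices with $h_i=h$ form *layer* $h$. If $i$ is the last of them, then $\mu_c(i)=\min(\mu_c,h)$.

For a monic polynomial $g$ over a ring, let $\mathrm{Fac}_{\mathbf k}(g)$ be the universal algebra over which $g$ is a product of monic polynomials of degrees $k_1,\dots,k_r$. It is free of multinomial rank. If $g=\prod g_\nu$ with the $g_\nu$ monic and pairwise comaximal, the Chinese remainder theorem gives
$$\mathrm{Fac}_{\mathbf k}(g)=\prod_{\sum\mathbf k_\nu=\mathbf k}\ \bigotimes_\nu \mathrm{Fac}_{\mathbf k_\nu}(g_\nu). \tag{4}$$

### 4.1 The modules

Take indeterminates $s$ and $t_c$, one for each colour $c$. Let $f_1,\dots,f_r$ be generic monic polynomials in $T$ of degrees $k_1,\dots,k_r$, and put $f=f_1\cdots f_r$. Let $R$ be the polynomial ring over $K[t]$ on the coefficients of the $f_j$, and put $B=R[s^{\pm1}]$.

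Let $\widetilde\Lambda=K[s,t,u_1,\dots,u_n]$. Each word $w$ defines a homomorphism
$$\phi_w:B\to\widetilde\Lambda[1/s],\qquad f_j\mapsto\prod_{w_i=j}(T-t_{c_i}-su_i).$$
For an integer matrix $\ell=(\ell_{jc})$, put $\ell(w)=\sum_i\ell_{w_ic_i}$ and
$$M(\ell)=\{g\in B:\ \phi_w(g)\in s^{-\ell(w)}\widetilde\Lambda\text{ for all }w\}.$$
The condition at $w$ depends only on its *type*, the matrix $N_{jc}=\#\{i:w_i=j,\ c_i=c\}$.

Give $t_c$ and the roots of the $f_j$ bidegree $(1,0)$. Give $s$ bidegree $(0,-1)$ and $u_i$ bidegree $(1,1)$. The maps $\phi_w$ are homogeneous, so $M(\ell)$ is bigraded.

Define $e_0=1$ and $e_1,\dots,e_n\in B$ by the Newton expansion
$$f(T)=\sum_{i=0}^n s^{h_i}e_i\prod_{j>i}(T-t_{c_j}). \tag{5}$$
We claim that $e_i\in M(0)$. For $i\ge1$, the element $s^{h_i}e_i$ is the divided difference of $f$ at $t_{c_i},\dots,t_{c_n}$. So it is a $K(t)$-linear combination of Taylor coefficients of $f$ at points $t_c$, where $c\in\{c_i,\dots,c_n\}$, of orders less than $\mu_c-\mu_c(i-1)$. Under $\phi_w$ such a coefficient is divisible by $s^{\mu_c(i-1)+1}$. This exponent equals $h_j$ for some $j\ge i$, so it is at least $h_i$. This proves the claim.

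Thus $M(\ell)$ is a module over the polynomial ring
$$\Lambda=K[s,t,e_1,\dots,e_n].$$
We have $B=\mathrm{Fac}_{\mathbf k}(f)[1/s]$ over $\Lambda$, and all $\phi_w$ restrict to the same map $\Lambda\to\widetilde\Lambda$.

Call $\ell$ **cyclic** if $\ell_{1c}\le\dots\le\ell_{rc}\le\ell_{1c}+1$ for every $c$. This implies
$$|\ell_{ja}+\ell_{j'b}-\ell_{jb}-\ell_{j'a}|\le1\quad\text{for all }j,j'\text{ and all colours }a,b. \tag{6}$$

**Theorem 4.** *If $\ell$ is cyclic, then $M(\ell)$ is free over $\Lambda$. The module $M(0)$ has a basis indexed by words, of bidegrees $(d(w),m(w))$.*

### 4.2 The divisor $s=0$

Let $\delta$ be the product of the differences $t_a-t_b$ of distinct colours occurring in the sequence. By (3) and (5), $s^{-\mu_c}f(t_c+sU)$ lies in $\Lambda[U]$. Its reduction mod $s$ is
$$\sum_{i:\ \mu_c(i)=h_i}e_i\,U^{\mu_c-h_i}\prod_{j>i,\ c_j\ne c}(t_c-t_{c_j}). \tag{7}$$
For an occurring colour $c$, the image of (7) over $(\widetilde\Lambda/s)[1/\delta]$ is a unit times $\prod_{c_i=c}(U-u_i)$.

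Let $i$ be the $h$-th index of colour $c$. The coefficient of $U^{\mu_c-h}$ in (7) is a unit of $K[t,1/\delta]$ times $e_i$, plus a combination of later $e_{i'}$ in the same layer. This is a triangular change of variables, so
$$(\Lambda/s)[1/\delta]=K[t,1/\delta][u]^{\prod_c\mathfrak S_{\mu_c}}. \tag{8}$$

Choose a word $w$ of each type $N$. Let $S_N\subset K[t,u]$ be the ring of polynomials symmetric in each set of variables $u_i$ with given $(w_i,c_i)$. It is free over (8) after inverting $\delta$.

**Lemma 5.** *For any $\ell$, the leading terms $s^{\ell(w)}\phi_w(g)\bmod s$ define an injection $M(\ell)/sM(\ell)\to\bigoplus_NS_N$. It becomes an isomorphism after inverting $\delta$. The $\Lambda$-module $M(\ell)$ is finitely generated and reflexive.*

*Proof.* If all leading terms of $g$ vanish, then $g/s\in M(\ell)$. This is injectivity.

Over $K[t,1/\delta]$, the equations $f_j=\prod_c(T-t_c)^{N_{jc}}$ define disjoint sections of $\operatorname{Spec}R[1/\delta]$, one for each type. Coprime factorizations lift uniquely. So $\phi_w|_{s=1}$ identifies the completion along the section $N$ with the $u$-adic completion of $S_N[1/\delta]$. By the Chinese remainder theorem, we can prescribe finite jets along all these sections independently. This gives surjectivity after inverting $\delta$.

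Evaluate a $\Lambda$-basis of $\mathrm{Fac}_{\mathbf k}(f)$ under all the $\phi_w$. By (4) over the fraction field of $\widetilde\Lambda$, the resulting square matrix is nonsingular. By (8), the $s$-adic valuation of $\widetilde\Lambda$ restricts to that of $\Lambda$. Cramer's rule now gives $M(\ell)\subset s^{-\nu}\mathrm{Fac}_{\mathbf k}(f)$ for some $\nu$, so $M(\ell)$ is finitely generated.

Finally, $M(\ell)$ is torsion-free, $M(\ell)[1/s]=B$ is free, and $M(\ell)/s$ is torsion-free over $\Lambda/s$. Hence $M(\ell)$ satisfies Serre's condition $S_2$ and is reflexive. ∎

### 4.3 Codimension three

Let $a\ne b$ be colours with $\mu_a\ge\mu_b\ge1$, and put $\gamma=\mu_a-\mu_b$. Let $(O,\mathfrak m)$ be the strict henselization of $\Lambda$ at the prime $(s,t_a-t_b,e_n)$. Let $D$ be the strict henselization of the discrete valuation ring $O_{(s)}$.

By (8), the polynomials (7) are separable over $D/s$. By Hensel's lemma, $f$ splits over $D$ with roots $t_{c_i}+su_i$, where the $u_i\in D$ of any one colour are distinct mod $s$. In particular each root has a colour.

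Translate $T$ so that $t_a=0$ and $t_b=\tau\in\mathfrak m$.

**Lemma 6.** *Over $O$, the polynomial $f$ is a product of monic factors which are pairwise comaximal over $O[1/s]$. Each factor either has roots of only one colour, or is quadratic with one root of colour $a$ and one of colour $b$.*

*Proof.* For each colour $c\neq a,b$, Hensel's lemma splits off the factor congruent to $(T-t_c)^{\mu_c}$ mod $s$. It is comaximal to its complement. We find $\gamma$ linear and $\mu_b$ quadratic factors in what remains.

*Linear factors.* Suppose $\gamma>0$, and reduce (7) for $c=a$ modulo $\mathfrak m$. Only indices with $\mu_a(i)=h_i$ and $\mu_b(i)=\mu_b$ contribute. They lie in the layers $\mu_b,\dots,\mu_a$ and include the last index of each of these layers.

So the coefficients are nonzero linear forms in disjoint sets of the variables $e_i$, except that setting $e_n=0$ may kill the constant term. Such a polynomial is separable of degree $\gamma$. Hensel's lemma gives roots $sv_1,\dots,sv_\gamma$ of $f$, with the $v_\nu\in O$ distinct mod $\mathfrak m$.

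*Quadratic factors.* Work in the ring $O[T,y]/(T(T-\tau)-sy)$. Put
$$H_i=\max(\mu_a(i),\mu_b(i)),\qquad U_i(T)=\prod_{j>i,\ c_j\ne a,b}(T-t_{c_j}).$$
Then $H_i\le\min(h_i,\mu_a)$, and (5) gives $(T-\tau)^\gamma f=s^{\mu_a}\Psi$, where
$$\Psi=\sum_i s^{h_i-H_i}e_i\,y^{\mu_a-H_i}\,T^{H_i-\mu_a(i)}(T-\tau)^{H_i-\mu_b(i)}\,U_i(T).$$
Modulo $\mathfrak m$ we have $T^2=0$ and $\Psi=\psi_0(y)+T\psi_1(y)$, with
$$\psi_0=y^\gamma\psi,\qquad \psi(y)=\sum_{i:\ \mu_a(i)=\mu_b(i)=h_i}e_i\,U_i(0)\,y^{\mu_b-h_i}.$$
As before, $\psi$ is separable of degree $\mu_b$. Its constant term can vanish only if $h_n=\mu_b$, which forces $\gamma=0$. So each root $\bar\beta$ of $\psi$ is a simple root of $\psi_0$, and $\bar\beta\ne0$ if $\gamma>0$.

Substitute $y=\alpha T+\beta$ and reduce $\Psi$ modulo
$$Q=T(T-\tau)-s(\alpha T+\beta).$$
The vanishing of the result is a pair of polynomial equations in $\alpha,\beta$. Modulo $\mathfrak m$ they read
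$$\psi_0(\beta)=0,\qquad \alpha\psi_0'(\beta)+\psi_1(\beta)=0.$$
The Jacobian at the solution over $\bar\beta$ is $\pm\psi_0'(\bar\beta)^2\neq0$. So each of the $\mu_b$ roots lifts to a solution in $O$, and the corresponding $Q$ divides $(T-\tau)^\gamma f$. If $\gamma>0$, then $Q(\tau)$ is $s$ times a unit. Hence $Q$ divides $f$ in all cases. Its roots have colours $a$ and $b$, since $Q\equiv T(T-\tau)$ mod $s$.

*Comaximality.* The differences $sv_\nu-sv_{\nu'}$ and the values $Q(sv_\nu)$ are $s$ times units. For two of the quadratics, $Q'-Q$ is $s$ times a unit of the local ring $O[T]/(Q)$, because $\bar\beta\ne\bar\beta'$. So the factors are pairwise comaximal over $O[1/s]$. Their degrees add up to $n$, so their product is $f$. ∎

**Lemma 7.** *If $\ell$ is cyclic, then $M(\ell)$ is free at every prime of height at most $3$ containing $e_n$.*

*Proof.* This is clear if the prime omits $s$. If it contains $s$ and omits $\delta$, it follows from Lemma 5. Otherwise the prime is $(s,t_a-t_b,e_n)$ for some $a,b$, and it suffices to show that $M(\ell)\otimes O$ is free.

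Let $g$ be a monic factor of $f$ over $O$. By (4), $\mathrm{Fac}_{\mathbf k'}(g)\otimes D[1/s]$ is a product of copies of $D[1/s]$, indexed by the assignments $w$ of letters to the roots of $g$. Call $\prod_ws^{-\ell(w)}D$ its *standard lattice*, where $\ell(w)$ is summed over the roots of $g$.

The module $M(\ell)\otimes D$ lies in the standard lattice for $f$. The inclusion is an isomorphism mod $s$, by Lemma 5 and (4), because the $u_i$ of each colour are distinct mod $s$. So $M(\ell)\otimes D$ equals the standard lattice.

For each factor $g$ in Lemma 6, we now give an $O[1/s]$-basis of $\mathrm{Fac}_{\mathbf k'}(g)[1/s]$ that is also a $D$-basis of the standard lattice.

* Suppose $g$ has a single colour $c$. Then $\tilde g(U)=s^{-\deg g}g(t_c+sU)$ is monic with coefficients in $O[1/s]\cap D=O$. Its roots are distinct mod $s$, and $\ell(w)$ is independent of $w$. Take a basis of $\mathrm{Fac}_{\mathbf k'}(\tilde g)$ multiplied by $s^{-\ell(w)}$.
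* Suppose $g$ is a two-coloured quadratic. If both roots receive the same letter, the algebra has rank one and we take a power of $s$. Otherwise it is $O[1/s][x]/(g(x))$, and the two values of $x$ in $D$ are congruent mod $s$ to $0$ and to the unit $\tau$. By (6), the two exponents $\ell(w)$ differ by at most one. So one of $\{1,x\}$, $\{s,x\}$, $\{s,x-\tau\}$, multiplied by a power of $s$, is a basis as required.

Take tensor products of these bases using (4). Since $\ell(w)$ is additive over the roots, we obtain a free $O$-submodule of $B\otimes O$ that agrees with $M(\ell)\otimes O$ after inverting $s$ and after tensoring with $D$. The two modules are reflexive and agree at all primes of height one, so they are equal. ∎

### 4.4 From codimension three to everywhere

The next lemma is a variant of Horrocks' splitting argument [Hor].

**Lemma 8.** *Let $\Lambda$ be a polynomial ring over a field, $e$ one of its variables, and $\Lambda'=\Lambda/e$. Let $M_0\supset M_1\supset\cdots$ be finitely generated reflexive modules with $M_{i+r}=eM_i$. Let $\iota_i:M_i/M_{i+1}\to P_i$ be injections into finitely generated free $\Lambda'$-modules. Suppose that*

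1. *each $\iota_i$ is an isomorphism at the primes of $\Lambda'$ of height at most $1$;*
2. *each $M_i$ is free at the primes of $\Lambda$ of height at most $3$ that contain $e$.*

*Then every $\iota_i$ is an isomorphism.*

*Proof.* Put $\bar M_i=M_i/M_{i+1}$. At a height two prime of $\Lambda'$, hypothesis 2 shows that $\bar M_i$ has depth at least two, so it is free over $\Lambda'$. By hypothesis 1, $\iota_i$ is an isomorphism there.

Suppose some cokernel is nonzero. Localize at a prime $\mathfrak m$ of least height in the union of the supports of the cokernels. Now all cokernels have finite length and $\dim\Lambda'\ge3$. Hence
$$H^1_{\mathfrak m}(\bar M_i)=\operatorname{coker}\iota_i,\qquad H^2_{\mathfrak m}(\bar M_i)=0 .$$
It follows that $H^2_{\mathfrak m}(M_i/eM_i)=0$. So $e$ acts surjectively on $H^2_{\mathfrak m}(M_i)$.

This last module has finite length. Indeed, it is Matlis dual to $\mathrm{Ext}^{\nu-2}(M_i,\Lambda)$, where $\nu=\dim\Lambda\ge4$. At a nonmaximal prime, a reflexive module has projective dimension at most $\nu-3$, so this Ext module vanishes there.

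Nakayama's lemma now gives $H^2_{\mathfrak m}(M_i)=0$ for all $i$. Reflexivity gives $H^1_{\mathfrak m}(M_i)=0$. The exact sequence
$$H^1_{\mathfrak m}(M_i)\to H^1_{\mathfrak m}(\bar M_i)\to H^2_{\mathfrak m}(M_{i+1})$$
shows that all cokernels vanish, a contradiction. ∎

### 4.5 Proof of Theorem 4

We use induction on $n$. For $n=0$ we have $M(\ell)=\Lambda$.

Let $c=c_n$. By (5), $\Lambda'=\Lambda/e_n$ is the ring attached to $c_1,\dots,c_{n-1}$. Let $M'_j(\ell)$ be the module for that sequence and $\mathbf k-\varepsilon_j$, taken to be zero if $k_j=0$. Substituting $f_j=(T-t_c)f_j'$ and multiplying by $s^{\ell_{jc}}$ defines a $\Lambda$-linear map
$$\mathrm{res}_j:M(\ell)\to M'_j(\ell).$$
The kernel of this substitution on $B$ is generated by $f_j(t_c)$. At a word of type $N$, this element has $s$-adic valuation exactly $N_{jc}$. Therefore
$$\ker(\mathrm{res}_j)=f_j(t_c)\,M(\ell+\varepsilon_{jc}), \tag{9}$$
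where $\varepsilon_{jc}$ is a matrix unit.

The map $\mathrm{res}_j$ is onto after inverting $s$. It is also onto at the prime $(s)$ of $\Lambda'$. Indeed, on the leading terms of Lemma 5 it sets one variable of letter $j$ and colour $c$ equal to zero. This is surjective on symmetric polynomials, and Nakayama's lemma applies.

For cyclic $\ell$, define the *pointer* $\pi_c$ to be the largest $j$ with $\ell_{jc}=\ell_{1c}$. Adding $\varepsilon_{\pi_cc}$ to $\ell$ gives a cyclic matrix with pointer $\pi_c-1$ mod $r$. Put $j_i=\pi_c-i$ mod $r$ for $i\ge0$, and define
$$\ell^{(i)}=\ell+\sum_{\nu<i}\varepsilon_{j_\nu c},\qquad M_i=\Bigl(\prod_{\nu<i}f_{j_\nu}(t_c)\Bigr)M(\ell^{(i)}).$$
By (9), these modules decrease, and $M_i/M_{i+1}$ injects into $M'_{j_i}(\ell^{(i)})$. The target is free by induction.

A full turn of the pointer multiplies the prefactor by $f(t_c)=s^{\mu_c}e_n$. It also adds $\mu_c$ to every $\ell(w)$. Hence $M_{i+r}=e_nM_i$. By Lemmas 5, 7 and 8, all the injections are isomorphisms.

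So $M(\ell)/e_n$ has a filtration with free quotients and is free over $\Lambda'$. The element $e_n$ is a nonzerodivisor on $M(\ell)$, and $2d-m$ is a positive grading on $\Lambda$. By graded Nakayama, homogeneous lifts of a basis of $M(\ell)/e_n$ form a basis of $M(\ell)$.

It remains to find the bidegrees. Index the basis elements coming from $M'_j$ by the words with $w_n=j$. For these, the pointer has passed the letters in $(j,\pi_c]$ and now stands at $j$. The prefactor contributes $\#\{i<n:w_i\in(j,\pi_c]\}$ to the first degree. Lifting through $\mathrm{res}_j$ contributes $\ell_{jc}$ to the second degree.

Start from $\ell=0$, where all pointers equal $r$. When index $i$ is removed, its pointer stands at $w_{i^+}$. So the first degrees add up to $d(w)$. When index $j$ is removed, the entry $\ell_{w_jc_j}$ counts the $i>j$ with $c_i=c_j$ and $w_j\in(w_i,w_{i^+}]$. So the second degrees add up to $m(w)$. ∎

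## 5. Proof of Theorem A

Choose distinct elements $\theta_c\in K$, and put
$$\mathcal A_{\mathbf k}=\mathrm{Fac}_{\mathbf k}\Bigl(\prod_i(T-\theta_{c_i})\Bigr).$$
Let $F_d$ be the image of the polynomials of degree at most $d$ in the roots of the $f_j$. By (4),
$$\mathcal A_{\mathbf k}=\prod_N\mathcal A_N,\qquad\mathcal A_N=\bigotimes_c\mathrm{Fac}_{(N_{1c},\dots,N_{rc})}\bigl((T-\theta_c)^{\mu_c}\bigr).$$
Grade $\mathcal A_N$ by degree in the shifted roots $x-\theta_c$. It is then the cohomology ring of a product of flag manifolds. Let $J^m$ be the part of degree at least $m$.

**Corollary 9.** *The algebra $\mathcal A_{\mathbf k}$ has a basis $(g_w)$ such that $F_d$ is spanned by the $g_w$ with $d(w)\le d$, and $J^m$ by those with $m(w)\ge m$. For each $j$, the restriction $\mathcal A_{\mathbf k}\to\mathcal A_{\mathbf k-\varepsilon_j}$ given by $f_j=(T-\theta_{c_n})f_j'$ maps $F_d\cap J^m$ onto $F_d\cap J^m$.*

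*Proof.* Write the basis of $M(0)$ as $s^{-m(w)}g_w$, with $g_w\in R$ homogeneous of degree $d(w)$.

Setting $s=1$ and $e_1=\dots=e_n=0$ shows that the $g_w$ form a homogeneous $K[t]$-basis of $\mathrm{Fac}_{\mathbf k}(\prod(T-t_{c_i}))$. Setting $t=\theta$ then gives the assertion about $F$.

By the definition of $M(0)$, we have $g_w\in J^{m(w)}$. By Lemma 5 and (8), setting $s=0$, $e_1=\dots=e_n=0$ and $t=\theta$ turns $M(0)$ into $\bigoplus_N\mathcal A_N$. So the degree $m(w)$ parts of the $g_w$ form a basis. This gives the assertion about $J$.

By construction, the $g_w$ with $w_n=r$ restrict to a basis of the same kind, with unchanged bidegrees. This proves the last assertion for $j=r$. Renumbering the letters proves it for every $j$. ∎

Now take $K=\mathbb F_p$, $\theta_c=c$ and $X=\mathrm{Fl}_{\mathbf k}(V)$. By the flag bundle theorem,
$$H^*_{\rm Bor}(X)=\mathrm{Fac}_{\mathbf k}\Bigl(\prod_i(T-c_it)\Bigr)$$
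over $H^*(BG)$, where the roots of $f_j$ are the Chern roots of $E_j$. The components of $X^G$ are the products of flag manifolds indexed by the types $N$. On them, an equivariant Chern root of colour $c$ restricts to $ct+u$, where $u$ is the ordinary Chern root.

Hence $(\mathcal A_{\mathbf k},F,J)$ is the doubly filtered algebra of §3 for $Y=X_+$. The same holds in the real case with Stiefel–Whitney roots. Corollary 9 verifies the hypothesis of Proposition 3 for the cells of §2. This proves Theorem A. ∎

## 6. Proof of Theorem B

Let $V=\mathbb C^{a+b\sigma}$, or its real analogue. Write $\mathcal A_k(V)$ for the algebra of $\mathrm{Gr}_k(V)$, and $x_1,\dots,x_k$ for the roots of $f_1$. Its components are indexed by the pairs $(k_0,k_1)$ with $k_0+k_1=k$ that give the multiplicities of the two characters in a fixed subspace.

Let $J^m_\ell$ consist of the classes lying in $J^{m-\ell k_1}$ on each component. Say that a class has *type* $(d,m)_\ell$ if it lies in $F_d\cap J^m_\ell$.

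If $c_n=0$, there is a sequence
$$0\to\mathcal A_k(V')\xrightarrow{\ x_1\cdots x_k\ }\mathcal A_k(V)\to\mathcal A_{k-1}(V')\to0. \tag{10}$$
The first map sends $F_d$ to $F_{d+k}$ and $J^m_{\ell-1}$ to $J_\ell^{m+k}$. The sequence is exact on each associated graded separately, where it is the classical Gysin sequence of the Grassmannian or of its fixed components. So a class of type $(d+k,m+k)_\ell$ in the kernel comes from a class of type $(d,m)_{\ell-1}$.

If $c_n=1$, apply the symmetry $E\mapsto E^\perp\otimes\sigma$. It exchanges the colours and changes $k_1$ by the constant $a-k$. It gives a sequence
$$0\to\mathcal A_{k-1}(V')\to\mathcal A_k(V)\to\mathcal A_k(V')\to0, \tag{11}$$
in which type $(d,m)_{\ell-1}$ on the left corresponds to type $(d+n-k,\,m+\ell+b-1)_\ell$ in the middle.

The restrictions in (10) and (11) come from a chain of Grassmannians $X_0\subset\dots\subset X_n$, some possibly empty. Here
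$$X_i=\mathrm{Gr}_{\kappa_i}(V_i),\qquad V_i=L_1\oplus\dots\oplus L_i,\qquad\kappa_i=k-\#\{j>i:c_j=0\}.$$

**Lemma 10.** *For $\ell\ge0$ and any layered ordering, every class on $X_i$ of type $(d,m)_\ell$ extends to a class on $X_n$ of the same type.*

*Proof.* For $\ell=0$ this is Corollary 9. We proceed by induction on $\ell$, using the following operators. For $0\le j<a$ and a symmetric polynomial $g$ in $k+1$ variables, put
$$\Theta_jg=\text{coefficient of }T^j\text{ in }f_1(T)\,g(x_1,\dots,x_k,T).$$

*Claim.* If $g$ has type $(d,m)_{\ell-1}$ in $\mathcal A_{k+1}(V)$, represented by a polynomial of degree at most $d$, then $\Theta_jg$ has type $(d+k-j,\,m+k-j)_\ell$ in $\mathcal A_k(V)$.

The degree bound is clear. On the component $\mathcal A_N$ indexed by $(k_0,k_1)$, factor $f_1=f_{10}f_{11}$ and $f_2=f_{20}f_{21}$ by colours, so that $f_{10}f_{20}=T^a$. The substitution $g\mapsto g(x,T)$ is a graded homomorphism from the component $(k_0+1,k_1)$ to $\mathcal A_N[T]/(f_{20})$. (Both rings are zero if $k_0=a$.) Multiplication by $f_{10}$ maps the latter ring to $\mathcal A_N[T]/(T^a)$ and raises degree by $k_0$. Multiplication by $f_{11}$ does not lower degrees, and extracting the coefficient of $T^j$ lowers them by $j$. So $\Theta_jg$ lies in degrees at least
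$$m-(\ell-1)k_1+k_0-j=m+k-j-\ell k_1.$$
This proves the claim.

Now use induction on $i$. The space $X_0$ is empty or a point, and the class $1$ extends because $\ell k_1\ge0$. Given a class on $X_i$, subtract an extension of its restriction to $X_{i-1}$. We may thus assume that it vanishes on $X_{i-1}$. By the symmetry above we may also assume $c_i=0$.

Put $\kappa=\kappa_i$ and $j=k-\kappa$, so $j<a$. By (10), the class is $x_1\cdots x_\kappa\, g$, where $g\in\mathcal A_\kappa(V_{i-1})$ has type $(d-\kappa,m-\kappa)_{\ell-1}$. The space $\mathrm{Gr}_\kappa(V_{i-1})$ belongs to the chain for $\mathrm{Gr}_{k+1}(V)$. By induction on $\ell$, the class $g$ extends to a class $\tilde g\in\mathcal A_{k+1}(V)$ of the same type.

By the claim, $\Theta_j\tilde g$ has type $(d,m)_\ell$. Restriction to $X_i$ sets $j$ of the variables equal to zero, which makes $f_1$ divisible by $T^j$. So the restriction of $\Theta_j\tilde g$ is
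$$\pm x_1\cdots x_\kappa\,\tilde g(x_1,\dots,x_\kappa,0,\dots,0)=\pm x_1\cdots x_\kappa\,g.\qquad∎$$

We can choose a layered ordering with $c_n=0$ if $a\ge b$, and with $c_n=1$ if $a<b$. For $\ell\ge0$, Lemma 10 shows that (10), respectively (11), is exact on classes of each type. For $\ell<0$, pass to orthogonal complements, which replaces $k_1$ by $b-k_1$. These are the three cases of (2). By induction on $n$,
$$\dim(F_d\cap J_\ell^m)=\#\{\text{monomials }q^{d'}z^{m'}\text{ of }P^\ell_k(a,b):\ d'\le d,\ m'\ge m\}. \tag{12}$$

The same recursion, carried out with Lemma 1, decomposes $X=\mathrm{Gr}_k(V)$ into cells $W$. Use the ordering $(E_1,E_2)$ in the first case of (2) and $(E_2,E_1)$ in the second. If $k_1$ is evaluated at the centre of each cell, then
$$\sum_W q^{\dim W}z^{\dim W^G+\ell k_1}=P_k^\ell(a,b).$$

Put $\xi=\ell\,\omega^\perp$ if $\ell\ge0$, and $\xi=-\ell\,\omega$ if $\ell<0$. In both cases $\xi^G$ has rank $\ell k_1$ plus a constant. The Thom space $X^\xi$ is cellular, with cells obtained by adding fibres of $\xi$ to the cells $W$.

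The Borel Thom class of $\xi$ restricts to the Thom class of $\xi^G$ times a unit of $\mathcal A_k(V)$. So the two filtrations for $X^\xi$ are $F$ and $J_\ell$, shifted by the same constants as the cells. By (12), Proposition 3 applies to $X^\xi$.

The Thom isomorphism of [CW] gives $\widetilde H_G^\beta(X^\xi)=H_G^{\beta-\xi}(X)$. Since $\omega^\perp=V-\omega$, the generators lie in the stated degrees. ∎

## 7. Proof of Theorem C

Order the colours periodically. Then $i^+=i+p$ and $h_i=\lceil i/p\rceil$.

**Part 1.** Number the cells of the rectangle with $a$ rows of length $p$ in reading order. The formula of Haglund, Haiman and Loehr [HHL] states that $\widetilde H_{(p^a)}(X;q,t)=\sum_wq^{\mathrm{inv}(w)}t^{\mathrm{maj}(w)}X_{w_1}\cdots X_{w_n}$, where
$$\mathrm{maj}(w)=\sum_{i\in\mathrm{Des}}h_i,\qquad \mathrm{inv}(w)=\#\{j<i<j+p:w_j>w_i\}-\sum_{i\in\mathrm{Des}}(ph_i-i).$$
By (1), $m=\mathrm{maj}$ and $d=\mathrm{inv}+p\cdot\mathrm{maj}$. In this case $d$ is the generalized major index studied by Assaf [As].

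**Part 2.** Let $\rho$ be the regular representation, and put $Z_b=\mathrm{Fl}_{(\mathbf k,bp)}(V\oplus b\rho)$. Then $Z_b$ is a stage of the filtration of $Z_{b+1}$, formed by the words whose last $p$ letters equal $r+1$. By Theorem A, all restriction maps in this tower are onto.

The union of the $Z_b$ is the equivariant classifying space of $\prod U(k_j)$, or of $\prod O(k_j)$ in the real case. By the Milnor sequence, its cohomology maps onto that of $Z_0=\mathrm{Fl}_{\mathbf k}(V)$.

**Part 3.** We allow any number $p$ of colours, not necessarily prime, and any field $K$ containing $p$ distinct elements $\theta_c$. Let $\mathcal A=\mathcal A_{(1,\dots,1)}$, with roots $x_1,\dots,x_n$. Put $y(T)=\prod_c(T-\theta_c)$ and $y_i=y(x_i)\in F_p\cap J^1$.

*Generation.* By Corollary 9, a class in $F_d\cap J^m$ extends to a class in $F_d\cap J^m$ of $\mathcal A_{(1,\dots,1,bp)}$, for any $b$. Eliminate the last factor by Euclidean division. This represents the extension by a polynomial $g(x_1,\dots,x_n)$ of degree at most $d$.

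For $b\ge m+n$, the components of this algebra correspond to all points of the grid $\{\theta_c\}^n$, and they have no relations in degrees below $m$. So $g$ vanishes to order $m$ on the grid, that is, $g\in(y_1,\dots,y_n)^m$. Now expand $g$ in the basis $x^\alpha y^\beta$ with all $\alpha_i<p$. Only terms with $|\beta|\ge m$ and $|\alpha|+p|\beta|\le d$ occur. Thus $K[x,y]\to\mathrm{gr}\,\mathcal A$ is onto.

*Duality.* Put $d_0=\binom n2$ and $m_0=p\binom a2$. Define $\int:\mathcal A\to K$ by antisymmetrizing and dividing by the Vandermonde determinant. This functional kills $F_{d_0-1}$ and induces Poincaré duality on $\mathrm{gr}_F\mathcal A$, the cohomology of the flag manifold. So the pairing $\int gg'$ is perfect, and $F_d^\perp=F_{d_0-d-1}$.

Each $\mathcal A_N$ has symmetric Betti numbers and top degree $m_0$. Counting dimensions gives $(J^m)^\perp=J^{m_0-m+1}$. Hence the basis dual to $(g_w)$ is also adapted to both filtrations, with complementary bidegrees. It follows that $\int$, on the component of bidegree $(d_0,m_0)$, induces a perfect pairing on $\mathrm{gr}\,\mathcal A$.

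*The kernel.* In $\mathrm{gr}\,\mathcal A$ we have $x_i^p=y_i^a=0$. Also, $\int\prod_ig_i(x_i)$ is the determinant of $g_1,\dots,g_n$ in $K[T]/(y^a)$, computed in the basis $T^\alpha y^\beta$. So, up to an overall sign, $\int$ sends a monomial of bidegree $(d_0,m_0)$ to its coefficient in $\Delta$. Since the pairing is perfect, the kernel of $K[x,y]\to\mathrm{gr}\,\mathcal A$ is $\mathrm{Ann}(\Delta)$.

In particular $\dim K[x,y]/\mathrm{Ann}(\Delta)=n!$. This dimension is unchanged by field extension, so the equality holds over every field.

Finally, in the real case Proposition 2 gives a surjective ring homomorphism $H_G^\star(X)\to\mathrm{gr}\,\mathcal A$. It factors through $H_G^\star(X)\otimes_{H_G^\star(\mathrm{pt})}\mathbb F_2$, which has the same dimension as $\mathrm{gr}\,\mathcal A$ by Theorem A. So the two rings are isomorphic. ∎
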